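# Zariski decompositions and the stability of the Khovanskii–Teissier inequality

Claude

*Autonomous unpublished manuscript*

*Abstract*: we prove a stability theorem with optimal exponent for the concavity of the volume on a compact Kähler $n$-fold. If $\alpha$ and $\beta$ are big $(1,1)$-classes of volume 1 whose midpoint has volume $(1+\delta)^n$, then some class lying below both has volume at least $1-20n^{3/2}\sqrt\delta$. For $\delta=0$ this is the solution of Teissier's problem: $\alpha$ and $\beta$ have the same positive part in Boucksom's divisorial Zariski decomposition. On toric manifolds we recover the stability theorem of Figalli, Maggi and Pratelli for convex bodies, with a constant of order $n^3$. We deduce that the Hessian of the volume is Lorentzian on the modified Kähler cone. These Hessians play on every compact Kähler manifold the role of the Beauville–Bogomolov form: the modified nef cone is dual to the pseudo-effective cone, and exceptional families of primes are recognized by a negative definite Gram matrix. We end with a second, cohomological proof of the main estimate and with the case of line bundles.

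## 1. Introduction

Zariski's decomposition of a divisor on a surface [Zar62] rests on the Hodge index theorem. S. Boucksom [Bou04] extended it to a pseudo-effective class $\alpha$ on a compact complex manifold. He writes $\alpha=Z(\alpha)+\{N(\alpha)\}$, where $Z(\alpha)$ is modified nef and $N(\alpha)$ is an exceptional divisor. On a surface or a hyper-Kähler manifold he describes this decomposition by means of a Lorentzian quadratic form. On a general compact Kähler $n$-fold $X$, what remains of that form is the volume $v$, and what remains of the Hodge index theorem is the concavity of $v^{1/n}$. This concavity is not strict, since $v(Z(\alpha))=v(\alpha)$.

B. Teissier [Tei82] asked for the equality case and for quantitative versions of the inequality. The equality case is known by work of Boucksom, Favre and Jonsson [BFJ09], Fu and Xiao [FX19], and Lehmann and Xiao [LX19]: the Zariski projections must be proportional. The quantitative tool in this theory is Diskant's inequality. It bounds the distance between two classes by $\delta^{1/n}$, where $\delta$ is the deficit in the concavity inequality. For $n\geq3$ this gives no information at second order, and thus no index theorem. Our purpose is to obtain the optimal bound $\delta^{1/2}$.

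Write $\gamma\leq\alpha$ when $\alpha-\gamma$ is pseudo-effective. For big classes with $v(\alpha)=v(\beta)=1$, set
$$d(\alpha,\beta):=1-\max\{v(\gamma):\ \gamma\leq\alpha,\ \gamma\leq\beta\}.$$
We will see that $d$ is a distance between the Zariski projections. Our main result (theorem 3.2) is that, on every compact Kähler $n$-fold,
$$v\Big(\frac{\alpha+\beta}{2}\Big)^{1/n}\ \geq\ 1+\frac{d(\alpha,\beta)^2}{400\,n^3}.$$
The exponent 2 is optimal. We do not determine the best order of the constant, which lies between $n^2$ and $n^3$.

When $X$ is toric, $d$ is the relative asymmetry of two polytopes. The inequality then becomes the refined Brunn–Minkowski inequality of Figalli, Maggi and Pratelli [FMP09, FMP10], which they proved by mass transportation. The best dependence on the dimension known to me in that case is $n^{5+o(1)}$. It comes from the work of Kolesnikov and Milman [KM22] together with later bounds on the Kannan–Lovász–Simonovits constant. The order $n^3$ therefore seems to be new even for convex bodies.

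The infinitesimal form of the theorem says that the Hessian $q_\alpha$ of the volume has signature $(1,h^{1,1}-1)$ wherever it is defined on the modified Kähler cone. This lets us extend Boucksom's hyper-Kähler picture to every $X$. A class is modified nef iff it is non-negative on the pseudo-effective cone for all the forms $q_\alpha$. A family of primes is exceptional iff its Gram matrix is negative definite for one of them.

The proof has two steps. We first study the largest class below $\alpha$ and $\beta$. The divisorial Zariski decomposition shows that the Lagrange multiplier $\ell$ of this extremal problem satisfies $0\leq\ell\leq\alpha^{n-1}$ on the pseudo-effective cone. We then prove a converse to the Hodge index theorem: such a linear form has Hodge norm at most $n$.

Throughout we use V. Tosatti's recent proof of the transcendental Morse inequality [Tos26]. For the second step we use a Monge–Ampère type equation solved by Fang and Ma [FM24]. The last section gives another proof of that step, which avoids this equation and has a worse constant.

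## 2. Technical preliminaries

Throughout, $X$ is a connected compact Kähler manifold of dimension $n\geq2$, $\omega$ is a fixed Kähler class, and classes lie in $H^{1,1}(X,\mathbf R)$. The source of a modification is always a compact Kähler manifold. We use the same letter for a divisor and its class. Statements of [Bou04] are numbered as in the preprint version.

### 2.1 Cones and the divisorial Zariski decomposition

We denote by $\mathcal E$ the pseudo-effective cone, which is closed and has compact base, and by $\mathcal B$ its interior, the big cone. The modified Kähler cone $\mathcal{MK}$ is the open convex cone of push-forwards of Kähler classes by modifications. Its closure is the modified nef cone $\mathcal{MN}$. We recall the following from sections 2.7 and 3 of [Bou04].

**(a)** For $\alpha\in\mathcal E$, the negative part $N(\alpha)=\sum\nu(\alpha,D)D$ is an effective $\mathbf R$-divisor, and $Z(\alpha)=\alpha-N(\alpha)$ is modified nef. Hence $\mathcal E$ is generated by the modified nef classes and the prime divisors. If $\alpha=p+E$ with $p$ modified nef and $E$ effective, then $N(\alpha)\leq E$ as divisors.

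**(b)** A prime $D$ is not contained in the non-Kähler locus $E_{nK}(\alpha)$ of a big class iff $\alpha$ contains a Kähler current with zero generic Lelong number along $D$. A big class is modified Kähler iff its non-Kähler locus contains no divisor. If $\theta\in\mathcal E$ and $\nu(\theta,D)=0$, then $D\not\subset E_{nK}(\theta+\varepsilon\omega)$ for every $\varepsilon>0$.

**(c)** If $p$ is big and modified nef, and $E$ is an effective $\mathbf R$-divisor supported in $E_{nK}(p)$, then $Z(p+E)=p$ (theorem 3.20).

**(d)** A family of primes is called exceptional when the convex cone generated by their classes meets $\mathcal{MN}$ only at $0$. These classes are then linearly independent.

### 2.2 The volume

The volume $v$ of [Bou02] is continuous, homogeneous of degree $n$, non-decreasing for $\leq$, and positive exactly on $\mathcal B$. It equals $\alpha^n$ on nef classes, and $v(Z(\alpha))=v(\alpha)$. It is invariant under pull-back by a modification and does not decrease under push-forward.

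By a *decomposition* of a big class $\alpha$ we mean a modification $\pi$ together with a relation $\pi^\star\alpha=a+E$, where $a$ is nef and $E$ is an effective $\mathbf R$-divisor. The Fujita approximation theorem of [Bou02] says that $v(\alpha)$ is the supremum of $a^n$ over all decompositions. With the Khovanskii–Teissier inequalities for nef classes [Dem93], it implies that $v^{1/n}$ is concave on $\mathcal E$.

Let $\langle\alpha^{n-1}\rangle$ be the movable intersection product of [BDPP13], and write
$$A(\alpha,\xi):=\langle\alpha^{n-1}\rangle\cdot\xi .$$
This is $\alpha^{n-1}\cdot\xi$ when $\alpha$ is Kähler. By construction, if $\alpha$ is big and $\zeta$ is Kähler, then
$$A(\alpha,\zeta)=\sup\ a^{n-1}\cdot\pi^\star\zeta, \tag{1}$$
the supremum being taken over all decompositions of $\alpha$.

**Theorem 2.1** ([Tos26], sections 1.1 and 1.2).

*(i) If $a,b$ are nef, then $v(a-b)\geq a^n-n\,a^{n-1}\cdot b$.*

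*(ii) The volume is locally $C^{1,1}$ on $\mathcal B$, and $dv_\alpha=nA(\alpha,\cdot)$.*

*(iii) For $\alpha$ big and $D$ prime, $A(\alpha,D)$ is the restricted volume of $\alpha$ along $D$. It vanishes iff $D\subset E_{nK}(\alpha)$.*

*(iv) The dual cone of $\mathcal E$ is the closure of the cone of classes of closed positive definite $(n-1,n-1)$-forms.*

Point (iii) builds on results of Witt Nyström and Vu, and (iv) on results of Toma and Fu–Xiao. The $C^{1,1}$ regularity in (ii) builds on work of Cao–Tosatti.

The cone of forms in (iv) is open and convex. It therefore contains every linear form which is positive on $\mathcal E\setminus\{0\}$. When $D\not\subset E_{nK}(\alpha)$, the usual description of restricted volumes [CT22, WN24] turns (iii) into
$$A(\alpha,D)=\sup\ a^{n-1}\cdot\widetilde D. \tag{2}$$
Here $\widetilde D$ is the strict transform of $D$, and the supremum is over the decompositions such that $\widetilde D$ is not a component of $E$.

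By (ii), homogeneity and concavity, we have for $\alpha\in\mathcal B$ and $\beta\in\mathcal E$
$$A(\alpha,\alpha)=v(\alpha),\qquad A(\alpha,\beta)\geq v(\alpha)^{1-1/n}\,v(\beta)^{1/n}. \tag{3}$$

**Lemma 2.2.** *Let $\alpha,\beta$ be big classes.*

*(i) Suppose that $S$ is a modified nef class, or a prime contained in neither $E_{nK}(\alpha)$ nor $E_{nK}(\beta)$. Then*
$$A(\alpha+\beta,S)^{\frac1{n-1}}\geq A(\alpha,S)^{\frac1{n-1}}+A(\beta,S)^{\frac1{n-1}}.$$

*(ii) Let $\theta\in\mathcal E$. If $S$ is a modified nef class, or a prime with $\nu(\theta,S)=0$, then $A(\alpha+\theta,S)\geq A(\alpha,S)$.*

*(iii) The form $A(\alpha,\cdot)$ is positive on $\mathcal{MN}\setminus\{0\}$. It is positive on $\mathcal E\setminus\{0\}$ iff $\alpha$ is modified Kähler.*

*Proof*: (i) Decompositions of $\alpha$ and $\beta$ can be pulled back to a common modification and added. If $S$ is prime, the claim follows from (2) and the Khovanskii–Teissier inequalities on a desingularization of $\widetilde S$. If $S$ is Kähler, it follows in the same way from (1) and the mixed Khovanskii–Teissier inequalities.

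Suppose next that $S=\mu_\star\zeta$, with $\mu$ a modification and $\zeta$ Kähler. The class $\mu^\star S-\zeta$ is a combination of $\mu$-exceptional primes $F$. For each of them, $v(\mu^\star\alpha+tF)=v(\alpha)$ when $t\geq0$, so $A(\mu^\star\alpha,F)=0$. Thus $A(\alpha,S)=A(\mu^\star\alpha,\zeta)$ for every big $\alpha$, and we are reduced to the Kähler case. The modified nef case follows by continuity in $S$.

(ii) If $S$ is a prime contained in $E_{nK}(\alpha)$, the right-hand side is zero. Otherwise, apply (i) to $\alpha$ and $\theta+\varepsilon\omega$, using (b), and let $\varepsilon\to0$.

(iii) Choose $\varepsilon>0$ with $\varepsilon\omega\leq\alpha$. For $S\in\mathcal{MN}\setminus\{0\}$, point (ii) gives $A(\alpha,S)\geq\varepsilon^{n-1}\omega^{n-1}\cdot S>0$. The second assertion follows from (a), (b) and (iii) of theorem 2.1, qed.

### 2.3 A Monge–Ampère type equation

We need the following case of the numerical criterion of Fang and Ma, which extends results of G. Chen, Datar–Pingali and Song.

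**Theorem 2.3** ([FM24]). *Let $\alpha$ be a Kähler class, $G$ a smooth closed positive definite $(n-1,n-1)$-form, and $\Omega$ a smooth positive volume form. Assume that*
$$\alpha^n=\{G\}\cdot\alpha+\int_X\Omega,\qquad n\,\alpha^{n-1}\cdot D>\{G\}\cdot D\quad\text{for every prime }D.$$
*Then $\alpha$ contains a Kähler form $\chi$ such that $\chi^n=G\wedge\chi+\Omega$.*

Their criterion involves subvarieties $V$ of all dimensions. For $\dim V\leq n-2$ it reads here $\alpha^{\dim V}\cdot V>0$, which is automatic.

## 3. The stability theorem

### 3.1 Statement

**Definition 3.1 (Common volume).** *The common volume of two big classes is*
$$\phi(\alpha,\beta):=\max\{v(\gamma):\ \gamma\in\mathcal E,\ \gamma\leq\alpha,\ \gamma\leq\beta\}.$$
*When $v(\alpha)=v(\beta)=1$, we set $d(\alpha,\beta):=1-\phi(\alpha,\beta)$.*

The maximum is taken over a compact set containing $\varepsilon\omega$ for small $\varepsilon$, so it is attained at a big class. The function $\phi^{1/n}$ is concave on $\mathcal B\times\mathcal B$, hence continuous.

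**Theorem 3.2.** *Let $\alpha,\beta$ be big classes with $v(\alpha)=v(\beta)=1$. Then*
$$v\Big(\frac{\alpha+\beta}{2}\Big)^{1/n}\geq1+\frac{d(\alpha,\beta)^2}{400\,n^3}
\qquad\text{and}\qquad
\langle\alpha^{n-1}\rangle\cdot\beta\geq1+\frac{d(\alpha,\beta)^2}{200\,n^3}.$$

The second inequality follows from the first. Indeed, the concave function $v((1-t)\alpha+t\beta)^{1/n}$ has derivative $A(\alpha,\beta)-1$ at $t=0$.

### 3.2 The largest common lower bound

The divisorial Zariski decomposition enters through the upper bound for $\ell$ in the following

**Lemma 3.3.** *Let $\alpha,\beta$ be big, and let $\gamma$ realize $\phi(\alpha,\beta)$. There are linear forms $\ell,\ell'$, non-negative on $\mathcal E$, such that*
$$A(\gamma,\cdot)=\ell+\ell',\qquad \ell(\alpha-\gamma)=0,\qquad \ell'(\beta-\gamma)=0.$$
*Moreover $\ell\leq A(\alpha,\cdot)$ on $\mathcal E$.*

*Proof*: since $\gamma$ is big, $dv_\gamma$ belongs to the normal cone at $\gamma$ of the convex set $(\alpha-\mathcal E)\cap(\beta-\mathcal E)$. The origin is interior to both sets, so this normal cone is the sum of their normal cones ([Roc70], corollary 23.8.1). This gives $\ell$ and $\ell'$.

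By (a), it is enough to prove $\ell(S)\leq A(\alpha,S)$ when $S$ is modified nef or prime. If $S$ is a component of $N(\alpha-\gamma)$, then $\varepsilon S\leq\alpha-\gamma$ for some $\varepsilon>0$, and thus $\ell(S)=0$. In all other cases, (ii) of lemma 2.2 applies with $\theta=\alpha-\gamma$, and yields $\ell(S)\leq A(\gamma,S)\leq A(\alpha,S)$, qed.

**Proposition 3.4.** *On big classes of volume 1, $d$ satisfies the triangle inequality, and $d(\alpha,\beta)=0$ iff $Z(\alpha)=Z(\beta)$.*

*Proof*: we first show that big classes $\gamma_1,\gamma_2\leq\beta$ satisfy
$$\phi(\gamma_1,\gamma_2)\geq v(\gamma_1)+v(\gamma_2)-v(\beta). \tag{4}$$
This is a cohomological analogue of the diamond inequality of Darvas, Di Nezza and Lu [DDL21].

Put $S=\beta-\gamma_1$, $\alpha_s=\gamma_1+sS$ and $h(s)=\phi(\alpha_s,\gamma_2)^{1/n}$, for $0\leq s\leq1$. Let $\gamma,\ell,\ell'$ be given by lemma 3.3 for the pair $(\alpha_s,\gamma_2)$. Let $\gamma'$ realize $\phi(\alpha_{s'},\gamma_2)$, where $s'>s$. By (3),
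$$h(s)^{n-1}h(s')\leq A(\gamma,\gamma')\leq\ell(\alpha_{s'})+\ell'(\gamma_2)=h(s)^n+(s'-s)\,\ell(S).$$
The upper right derivative of the continuous function $h^n$ is therefore at most
$$n\ell(S)\leq nA(\alpha_s,S)=\frac d{ds}v(\alpha_s).$$
Since $h(1)^n=v(\gamma_2)$, integration gives (4). The triangle inequality follows by taking for $\gamma_1,\gamma_2$ classes which realize $\phi(\alpha,\beta)$ and $\phi(\beta,\alpha')$.

If $Z(\alpha)=Z(\beta)$, this class is a common lower bound of volume 1. Conversely, let $\gamma$ be a common lower bound of volume 1, and set $p=Z(\gamma)$. The volume is constant on the segment $[p,\alpha]$, so $A(p,\alpha-p)=0$. By (a), lemma 2.2 and theorem 2.1, $\alpha-p$ is then the class of an effective divisor supported in $E_{nK}(p)$. Hence $Z(\alpha)=p$ by (c), and likewise $Z(\beta)=p$, qed.

### 3.3 A converse to the Hodge index theorem

Let $\alpha$ be a Kähler class with $\alpha^n=1$. On the hyperplane of primitive classes $\{\xi:\alpha^{n-1}\cdot\xi=0\}$, the form
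$$Q_\alpha(\xi):=-\alpha^{n-2}\cdot\xi^2$$
is positive definite. We need a lower bound for it which does not depend on $X$.

**Proposition 3.5.** *Let $\ell$ be a linear form such that $0\leq\ell(S)\leq\alpha^{n-1}\cdot S$ for all $S\in\mathcal E$. Then every primitive class $\xi$ satisfies*
$$\ell(\xi)^2\leq\kappa\,(n-1)\,Q_\alpha(\xi), \tag{5}$$
*with $\kappa=n$.*

*Proof*: replacing $\ell$ by $(1-2\varepsilon)\ell+\varepsilon\alpha^{n-1}$, we may assume that both inequalities in the hypothesis are strict on $\mathcal E\setminus\{0\}$. By (iv) of theorem 2.1, $\ell$ is represented by a closed positive definite form $G$. Choose a positive volume form $\Omega$ of mass $1-\ell(\alpha)>0$. Theorem 2.3 provides a Kähler form $\chi\in\alpha$ with
$$G\wedge\chi\leq\chi^n.$$

Let $\sigma$ be the $\chi$-harmonic representative of $\xi$. It is pointwise primitive, so its eigenvalues $x_1,\dots,x_n$ with respect to $\chi$ have zero sum. With $|x|^2=\sum x_i^2$, we get
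$$|x|^2\chi^n=-n(n-1)\,\sigma^2\wedge\chi^{n-2}.$$
On the other hand $-|x|\chi\leq\sigma\leq|x|\chi$. Since $\chi^n$ has mass 1,
$$|\ell(\xi)|\leq\int_X|x|\,G\wedge\chi\leq\int_X|x|\,\chi^n\leq\Big(\int_X|x|^2\chi^n\Big)^{1/2}=\big(n(n-1)Q_\alpha(\xi)\big)^{1/2},$$
qed.

### 3.4 Proof of theorem 3.2

Define $\delta\geq0$ by $v(\frac{\alpha+\beta}2)^{1/n}=1+\delta$. Suppose that (5) holds on all compact Kähler $n$-folds with some constant $\kappa\geq1$. We will show that
$$d(\alpha,\beta)\leq20\,n\sqrt{\kappa\delta}. \tag{6}$$
The theorem is the case $\kappa=n$.

We first assume that $\alpha$ and $\beta$ are Kähler. Since $d\leq1$, we may also assume that $\sqrt{\kappa\delta}\leq1/(20n)$.

**Choice of a base point.** Put $\alpha_s=(1-s)\alpha+s\beta$ and $f(s)=(\alpha_s^n)^{1/n}$. This function is smooth and concave, with $f(0)=f(1)=1$ and $f(1/2)=1+\delta$. Hence $1\leq f\leq1+2\delta$, and both $f(1/4)$ and $f(3/4)$ are at least $1+\delta/2$. The mean value theorem for second differences gives $t\in[1/4,3/4]$ with
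$$-f''(t)\leq16\,\delta .$$
The tangent $L(s)=f(t)+(s-t)f'(t)$ is at least 1 on $[0,1]$ and at most $1+2\delta$ at $t$. Thus $L\leq1+8\delta$ on $[0,1]$.

Let $b_s=\alpha_s/f(s)$, a Kähler class of volume 1, and let $a=b_t$. The class $\xi=\beta-\alpha-f'(t)a$ is primitive for $a$. A direct computation gives
$$(n-1)Q_a(\xi)=-f(t)f''(t)\leq25\,\delta,\qquad b_s=\frac{L(s)\,a+(s-t)\,\xi}{f(s)}. \tag{7}$$

**Distance to the base point.** Put $w_s=\phi(a,b_s)^{1/n}$, and let $\gamma,\ell,\ell'$ be given by lemma 3.3 for the pair $(a,b_s)$. By (3),
$$w_s^{n-1}(1-w_s)\leq A(\gamma,b_s-\gamma)=\ell(b_s-\gamma)=\ell(b_s-a).$$
Now $0\leq\ell\leq a^{n-1}$ on $\mathcal E$. In particular $0\leq\ell(a)\leq1$, and (5) applies to $\ell$. With (7) and $\sqrt\delta\leq1/40$, we obtain
$$w_s^{n-1}(1-w_s)\leq8\delta+5|s-t|\sqrt{\kappa\delta}\leq\Big(\frac15+5|s-t|\Big)\sqrt{\kappa\delta}<\frac1{3n}. \tag{8}$$

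Since $(1-1/n)^{n-1}>1/3$, inequality (8) shows that $w_s$ never takes the value $1-1/n$. But $w_s$ is continuous in $s$, and $w_t=1$. Therefore $w_s>1-1/n$ and $w_s^{n-1}>1/3$ for all $s$. Using (8) again,
$$d(a,b_s)=1-w_s^n\leq n(1-w_s)\leq3n\Big(\frac15+5|s-t|\Big)\sqrt{\kappa\delta}.$$
We add these bounds for $s=0$ and $s=1$. Proposition 3.4 gives $d(\alpha,\beta)\leq\frac{81}{5}n\sqrt{\kappa\delta}$, which proves (6) for Kähler classes. By continuity, (6) also holds for nef classes of volume 1.

**The general case.** Let $\alpha,\beta$ be big, and fix $0<\theta<1$. By Fujita approximation there are a modification $\pi$ and nef classes $a,b$ of volume 1 upstairs such that $\theta a\leq\pi^\star\alpha$ and $\theta b\leq\pi^\star\beta$. Then
$$v\Big(\frac{a+b}2\Big)^{1/n}\leq\frac{1+\delta}{\theta}.$$
If $\gamma$ lies below $a$ and $b$, then $\theta\pi_\star\gamma$ lies below $\alpha$ and $\beta$. Consequently
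$$\phi(\alpha,\beta)\geq\theta^n\phi(a,b)\geq\theta^n\Big(1-20n\sqrt{\kappa\big(\tfrac{1+\delta}{\theta}-1\big)}\Big).$$
Letting $\theta\to1$ concludes the proof of theorem 3.2.

### 3.5 Sharpness and convex bodies

On $X=(\mathbf P^1)^n$, the big cone is the positive orthant and the volume is proportional to $x_1\cdots x_n$. Let $m=\lfloor n/2\rfloor$, and let $\alpha$ have volume 1. Obtain $\beta$ from $\alpha$ by multiplying $m$ coordinates by $e^{\varepsilon}$ and $m$ others by $e^{-\varepsilon}$. Then
$$d=1-e^{-m\varepsilon},\qquad 1+\delta=\cosh(\varepsilon/2)^{2m/n},$$
so $d^2/\delta\to4mn$ as $\varepsilon\to0$. The exponent 2 is thus optimal, and the constant must be at least of order $n^2$.

One cannot replace $d$ by the inradius used in Diskant's inequality. On the blow-up of $\mathbf P^n$ at a point, the normalizations of $H$ and $H-\varepsilon E$ have a deficit of order $\varepsilon^n$. However, $tH\leq H-\varepsilon E$ forces $t\leq1-\varepsilon$.

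**Corollary 3.6.** *Let $K,L\subset\mathbf R^n$ be convex bodies of volume 1. Then*
$$\Big|\frac{K+L}2\Big|^{1/n}\geq1+\frac1{400\,n^3}\Big(\min_{x\in\mathbf R^n}|K\setminus(L+x)|\Big)^2.$$

*Proof*: by approximation we may assume that $K$ and $L$ are polytopes with rational facet normals. They define nef classes $\alpha,\beta$ on a common smooth projective toric manifold. A big class $\gamma$ on this manifold has a polytope $P_\gamma$, defined up to translation, and $v(\gamma)=n!\,|P_\gamma|$.

The cone $\mathcal E$ is generated by the toric divisors. If $\gamma\leq\alpha$ and $\gamma\leq\beta$, each of $K$ and $L$ therefore contains a translate of $P_\gamma$. Hence $\phi(\alpha,\beta)\leq n!\max_x|K\cap(L+x)|$, and theorem 3.2 applies after normalization, qed.

## 4. Lorentzian forms on a compact Kähler manifold

We call a big class $\alpha$ *regular* when $dv$ is differentiable at $\alpha$. Almost every big class is regular, by theorem 2.1 and Rademacher's theorem. For such a class we set
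$$q_\alpha:=\frac1{n(n-1)}\,d^2v_\alpha .$$
When $\alpha$ is Kähler, $q_\alpha(\xi,\xi')=\alpha^{n-2}\cdot\xi\cdot\xi'$. On a hyper-Kähler manifold, the volume is a power of the Beauville–Bogomolov form on $\mathcal{MK}$ ([Bou04], proposition 4.12). There $q_\alpha$ is a positive multiple of that form on $\alpha^\perp$.

### 4.1 The Hodge index theorem

For $\alpha\in\mathcal{MK}$, lemma 2.2 shows that
$$\|\xi\|_\alpha:=\inf\{A(\alpha,S+S'):\ \xi=S-S',\ S,S'\in\mathcal E\}$$
is a norm.

**Theorem 4.1.** *Let $\alpha$ be a regular modified Kähler class of volume 1. If $A(\alpha,\xi)=0$, then*
$$-q_\alpha(\xi,\xi)\geq\frac{\|\xi\|_\alpha^2}{200\,n(n-1)}.$$
*In particular, $q_\alpha$ has signature $(1,h^{1,1}(X)-1)$.*

*Proof*: put $Q=-q_\alpha(\xi,\xi)$, and let $\beta$ be the positive multiple of $\alpha+\varepsilon\xi$ which has volume 1. Taylor's formula gives
$$\beta=\alpha+\varepsilon\xi+O(\varepsilon^2),\qquad v\Big(\frac{\alpha+\beta}2\Big)=1+\frac{n(n-1)}8\,Q\,\varepsilon^2+o(\varepsilon^2). \tag{9}$$
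By theorem 3.2, $d=d(\alpha,\beta)$ satisfies $d^2\leq50n^3(n-1)Q\varepsilon^2+o(\varepsilon^2)$.

Let $\gamma$ realize $\phi(\alpha,\beta)$. By (3),
$$A(\alpha,\alpha-\gamma)\leq1-(1-d)^{1/n}=d/n+O(\varepsilon^2).$$
The same bound holds for $A(\alpha,\beta-\gamma)$, because $A(\alpha,\beta-\alpha)=O(\varepsilon^2)$. Hence $\varepsilon\|\xi\|_\alpha\leq2d/n+O(\varepsilon^2)$, and the inequality follows as $\varepsilon\to0^+$. Finally, $q_\alpha(\alpha,\cdot)=A(\alpha,\cdot)$ by homogeneity, which gives the signature, qed.

The bijectivity in the next statement goes back to Lehmann and Xiao [LX19] in the algebraic case. The new point is the Lipschitz bound.

**Corollary 4.2.** *The map $\alpha\mapsto\langle\alpha^{n-1}\rangle$ is a locally bi-Lipschitz bijection from $\mathcal{MK}$ onto the interior of the dual cone of $\mathcal E$.*

*Proof*: let $g$ be a linear form which is positive on $\mathcal E\setminus\{0\}$. A class $\eta$ maximizing $v$ on $\mathcal E\cap\{g=1\}$ satisfies $A(\eta,\cdot)=v(\eta)g$. It is modified Kähler by lemma 2.2, and rescaling it proves surjectivity.

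By (3), $v(\alpha)^{1-1/n}$ is the infimum of $A(\alpha,\zeta)$ over big classes $\zeta$ of volume 1. It is thus a concave, hence locally Lipschitz, function of $\langle\alpha^{n-1}\rangle$. So it remains to compare two classes $\alpha,\beta$ of volume 1.

Fix a norm $|\cdot|$, and $c>0$ such that $A(\alpha,S)$ and $A(\beta,S)$ are at least $c|S|$ on $\mathcal E$. If $\gamma$ realizes $\phi(\alpha,\beta)$, then $c|\alpha-\gamma|$ and $c|\beta-\gamma|$ are at most $d(\alpha,\beta)$, by (3). Theorem 3.2 now gives
$$\big(\langle\alpha^{n-1}\rangle-\langle\beta^{n-1}\rangle\big)\cdot(\beta-\alpha)\geq\frac{d(\alpha,\beta)^2}{100\,n^3}\geq\frac{c^2}{400\,n^3}\,|\alpha-\beta|^2 .$$
This proves injectivity and the Lipschitz bound for the inverse, qed.

### 4.2 The dual pseudo-effective cone

The following extends theorem 4.1 and proposition 4.4 of [Bou04].

**Theorem 4.3.** *A class $\xi$ is modified nef iff $q_\alpha(\xi,S)\geq0$ for every $S\in\mathcal E$ and every regular $\alpha\in\mathcal{MK}$. Moreover $q_\alpha(D,D')\geq0$ for distinct primes $D,D'$.*

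*Proof*: the direct implication and the last assertion follow by differentiating (ii) of lemma 2.2, with $\theta=t\xi$ and $\theta=tD'$ respectively.

Conversely, suppose that the inequalities hold. For $S\in\mathcal E$, the locally Lipschitz function $A(\cdot,S)$ has almost everywhere a non-negative derivative in the direction $\xi$. It is therefore non-decreasing in that direction on $\mathcal{MK}$.

As long as $\omega_t=\omega+t\xi$ stays in $\mathcal{MK}$, with $t\geq0$, we thus have $A(\omega_t,\cdot)\geq\omega^{n-1}$ on $\mathcal E$. Evaluating on $\omega_t$ and using (3) gives $v(\omega_t)\geq v(\omega)$. At a first exit time, $\omega_t$ would still be big, and $A(\omega_t,\cdot)$ would still be positive on $\mathcal E\setminus\{0\}$. By lemma 2.2 it would lie in the open cone $\mathcal{MK}$, which is absurd. So the whole ray lies in $\mathcal{MK}$, and $\xi=\lim\omega_t/t$ is modified nef, qed.

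### 4.3 Exceptional divisors

We now extend theorem 4.5 of [Bou04].

**Theorem 4.4.** *A family of distinct primes $D_1,\dots,D_r$ is exceptional iff its Gram matrix $(q_\alpha(D_i,D_j))$ is negative definite for some regular $\alpha\in\mathcal{MK}$.*

*Proof*: by theorem 4.3, a modified nef class has non-negative square for every $q_\alpha$. The condition is therefore sufficient.

Assume that the family is exceptional. Let $U$ be a small open set of Kähler classes in an affine subspace complementary to the span of the $D_i$. By (d), the map $(a,x)\mapsto a+\sum x_iD_i$ gives affine coordinates. For $a\in U$ and $x\in\mathbf R_{\geq0}^r$, put $h(a,x)=v(a+\sum x_iD_i)$.

For fixed $a$, the function $h$ is bounded. Indeed, by (a) we have $Z(a+\sum x_iD_i)=a+\sum x_i'D_i$ with $x'\geq0$. The set of $x'\geq0$ for which this class is modified nef is closed and convex. It contains no ray since the family is exceptional, so it is compact.

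Take $y\in\mathbf R^r$ with $0<y_i<n\,a^{n-1}\cdot D_i$. Then $h(a,x)-y\cdot x$ attains its maximum on $\mathbf R^r_{\geq0}$. On the face $x_i=0$, lemma 2.2 gives $\partial h/\partial x_i\geq n\,a^{n-1}\cdot D_i>y_i$. So a maximum point is interior, and $\nabla_xh=y$ there.

The corresponding class $\alpha$ has $A(\alpha,D_i)=y_i/n>0$. For every other prime $D$, it has $A(\alpha,D)\geq a^{n-1}\cdot D>0$. Hence $\alpha\in\mathcal{MK}$.

Finally, the map $(a,x)\mapsto(a,\nabla_xh)$ is locally Lipschitz. By the area formula, the points which are not regular or have zero Jacobian are sent to a null set. Choose $(a,y)$ outside this set. Then $\alpha$ is regular and its Gram matrix is invertible. This matrix is negative semi-definite at a maximum, hence negative definite, qed.

## 5. The algebraic approach

### 5.1 Cutting two classes at the same speed

We give a proof of (5) which uses only the volume function. Together with section 3.4, it proves theorem 3.2 without theorem 2.3, with a constant that still depends only on $n$. The idea of removing equal volumes from two bodies comes from the Hadwiger–Ohmann and Knothe proofs of the Brunn–Minkowski inequality.

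**Proposition 5.1.** *Inequality (5) holds with $\kappa=5(3n)^{n-1}$.*

*Proof*: put $g=\frac12(\alpha^{n-1}+\ell)$, so that $\frac12\alpha^{n-1}\leq g\leq\alpha^{n-1}$ on $\mathcal E$. Let $\eta_0$ maximize the volume on $\mathcal E\cap\{g=g(\alpha)\}$. Then $A(\eta_0,\cdot)=cg$ with $c=v(\eta_0)/g(\alpha)\geq1$. Hence $\eta_0$ is modified Kähler, and $\alpha^{n-1}\cdot\eta_0\leq2$.

Set $\tau=1/(3n)$ and $\eta=\tau\eta_0$. Write $\eta=\mu_\star\zeta$ with $\zeta$ Kähler. Applying (i) of theorem 2.1 to $\mu^\star\alpha-\zeta$ shows that $\alpha-\eta$ is big. The Siu decomposition of a Kähler current with analytic singularities in this class gives
$$\alpha-\eta=S_0+S_1+\dots+S_r,$$
where $S_0$ is modified Kähler and the other $S_j$ are positive multiples of primes.

The segment $\alpha_t=\alpha-t\sum S_j$, $0\leq t\leq1$, lies in $\mathcal{MK}$. By (i) of lemma 2.2,
$$a_j(t):=A(\alpha_t,S_j)\geq\min\{A(\alpha,S_j),A(\eta,S_j)\}\geq\tau^{n-1}g(S_j). \tag{10}$$

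Let $\beta$ be a class of volume 1 near $\alpha$, and solve
$$\frac{d\beta_t}{dt}=-\sum_j\lambda_jS_j,\qquad\lambda_j=\frac{A(\alpha_t,S_j)}{A(\beta_t,S_j)},\qquad\beta_0=\beta .$$
This equation is locally Lipschitz on $\mathcal{MK}$, and $\alpha_t$ is its solution when $\beta=\alpha$. For $\beta$ close to $\alpha$, the solution therefore exists on $[0,1]$, and the $\lambda_j$ are uniformly close to 1. By construction, $v(\beta_t)=v(\alpha_t)$.

Put $m_t=\frac12(\alpha_t+\beta_t)$ and $\Delta(t)=v(m_t)-v(\alpha_t)$, which is non-negative by concavity. Lemma 2.2 and the arithmetic-geometric inequality give $A(m_t,S_j)\geq a_j/\sqrt{\lambda_j}$. Hence
$$-\Delta'(t)\geq n\sum_ja_j\Big(\frac{1+\lambda_j}{2\sqrt{\lambda_j}}-1\Big)\geq\frac n9\sum_ja_j(\lambda_j-1)^2 .$$
We integrate and use (10):
$$\sum_jg(S_j)\int_0^1(\lambda_j-1)^2dt\leq\frac9n\,\tau^{1-n}\Delta(0).$$

At $t=1$ we have $v(\beta_1)=v(\eta)$. Since $g$ is proportional to $A(\eta,\cdot)$, inequality (3) gives $g(\beta_1)\geq g(\eta)$. We also have $\sum g(S_j)\leq g(\alpha)\leq1$. By the Cauchy–Schwarz inequality,
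$$g(\alpha-\beta)\leq\sum_jg(S_j)\int_0^1(1-\lambda_j)\,dt\leq\Big(\frac9n\,\tau^{1-n}\Delta(0)\Big)^{1/2}.$$

Now take for $\beta$ the normalization of $\alpha\pm\varepsilon\xi$, use (9), and let $\varepsilon\to0$. We get $g(\xi)^2\leq\frac98\tau^{1-n}(n-1)Q_\alpha(\xi)$. Since $\ell(\xi)=2g(\xi)$, the proposition follows.

### 5.2 Line bundles

For line bundles, theorem 3.2 says that near equality forces two linear series to share most of their sections.

**Theorem 5.2.** *Let $L,M$ be big line bundles on a projective $n$-fold $X$, with $v(L)=v(M)=V$ and $v(L+M)=2^n(1+\delta)^nV$. For every $\varepsilon>0$ there are a big $\mathbf Q$-divisor $P$ and effective $\mathbf Q$-divisors $E,F$ such that*
$$L\sim_{\mathbf Q}P+E,\qquad M\sim_{\mathbf Q}P+F,\qquad v(P)\geq\big(1-20n^{3/2}\sqrt\delta-\varepsilon\big)V .$$

*Proof*: we repeat section 3 with all classes in $NS(X)_{\mathbf R}$. This space is stable under the Zariski projection, and Fujita approximations of its big classes can be chosen algebraic.

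The only point to check is that proposition 3.5 applies to the multiplier $\ell$. This is now a real curve class, and $\ell$ and $\alpha^{n-1}-\ell$ are non-negative on effective divisors. By [BDPP13], both are limits of positive combinations of push-forwards of complete intersection curves. They are thus non-negative on all of $\mathcal E$, as required.

We obtain a big class $\gamma\in NS(X)_{\mathbf R}$ below $L$ and $M$, with $v(\gamma)\geq(1-20n^{3/2}\sqrt\delta)V$. Choose a $\mathbf Q$-divisor $P$ whose class is close to $\theta\gamma$, with $\theta<1$ close to 1. Then $L-P$ and $M-P$ are big, hence $\mathbf Q$-linearly equivalent to effective divisors, qed.
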